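# Threefold flips and the log canonical minimal model program in characteristics two and three

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

**Previous results.** Hacon and Xu [HX15] constructed threefold flips with standard coefficients in characteristic $p>5$. Building on this and on [CTX15, Bir16, BW17, GNT19, Wal18], Hashizume, Nakamura and Tanaka [HNT20, Theorem 1.1] proved that log canonical threefold pairs over a perfect field of characteristic $p>5$ admit a terminating minimal model program (MMP).

Hacon and Witaszek [HWb] constructed flips for $p=5$, which extends the theory to $p>3$. This is the range used in current work, such as [BWX26, §2]. For $p=2,3$ the MMP was known in special relative settings, notably over a $\mathbb Q$-factorial birational base and for dlt degenerations over a curve [HWa]. To my knowledge, the existence of general flips in these characteristics was open.

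**New results.** We remove the restriction on the characteristic.

A *pl-flipping contraction* is a small projective birational morphism $f\colon X\to Z$ of normal threefolds with $\rho(X/Z)=1$, together with a $\mathbb Q$-factorial plt pair $(X,S+B)$. Here $B$ is a $\mathbb Q$-divisor, $S=\lfloor S+B\rfloor$ is prime, and both $-S$ and $-(K_X+S+B)$ are $f$-ample.

**Theorem 1.** *Over an algebraically closed field of any characteristic $p>0$, every three-dimensional pl-flipping contraction has a flip.*

**Theorem 2.** *Let $k$ be a perfect field of any characteristic $p>0$. Let $(X,\Delta)$ be a three-dimensional log canonical pair over $k$, where $\Delta$ is an $\mathbb R$-divisor. Let $X\to Z$ be a projective morphism to a quasi-projective $k$-scheme. Then there is a $(K_X+\Delta)$-MMP over $Z$ that terminates. It ends with $K+\Delta$ nef over $Z$ if $K_X+\Delta$ is pseudo-effective over $Z$, and with a Mori fibre space otherwise.*

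Both theorems are new for $p=2,3$. Sections 3–5 prove Theorem 1 from the characteristic-free results quoted in Section 2. Theorem 2 follows by the published reduction of the MMP to pl-flips, as in [HWb] for $p=5$. I do not reprint that reduction. Section 6 gives the changes needed in low characteristic.

**Method.** Suppose that a flip does not exist. We choose a complement, extract a log canonical place, and play a two-ray game. This produces another pl-flipping contraction without a flip. The strategy comes from Shokurov [Sho92] and [HWb].

The new ingredient is an invariant $\lambda V$, where $K_X+S+B\equiv_Z\lambda S$ and $V$ is a local volume on $S$. It increases strictly at each step. This increase lets us use complements of one fixed index throughout, and Alexeev's boundedness theorem then gives a contradiction. The comparison of local and global volumes is modelled on arguments of Fujita and Liu [Fjt18, Liu18].

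## 2. Quoted results

In Sections 2–5 the ground field is algebraically closed of characteristic $p>0$, and boundaries are rational. For a prime divisor $D$, we write $D^\nu$ for its normalisation and $\operatorname{Diff}_D(\Delta)$ for the different on $D^\nu$. Log discrepancies are written $a(F;X,\Delta)$. Everything in this section holds for every $p$.

**(F1)** [HWa, Theorem 1.1, Corollary 1.4] Let $Y\to X$ be a projective birational morphism of $\mathbb Q$-factorial threefolds. If $(Y,\Delta)$ is dlt and $\lfloor\Delta\rfloor$ contains the exceptional locus, there is a terminating $(K_Y+\Delta)$-MMP over $X$. In particular, $\mathbb Q$-factorial lc threefold pairs have $\mathbb Q$-factorial dlt modifications.

**(F2)** [HWa, Theorem 1.2, Corollary 1.5] A $\mathbb Q$-factorial threefold pair $(Y,D+\Delta)$ is plt near $D$ if and only if $(D^\nu,\operatorname{Diff}_D\Delta)$ is klt. In that case $D^\nu\to D$ is a universal homeomorphism. If $(Y,D)$ is plt near $D$, applying this to $(1-\epsilon)\Delta$ gives the same equivalence with "lc" on both sides.

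**(F3)** [HX15; HWb, Theorem 2.1] A pl-flipping contraction has a flip if $(S^\nu,\operatorname{Diff}_SB)$ is globally $F$-regular over $f(S)$.

**(F4)** [HWa, Lemmas 2.2 and 3.3] Let $(U,\Gamma+D)$ be a plt surface pair with reduced part a prime divisor $\Gamma$, and let $U\to T$ be projective and birational. The pair is purely globally $F$-regular over a neighbourhood of the image of $\Gamma$ in each of the following cases:

1. $-(K_U+\Gamma+D)$ is ample over $T$, and $(\Gamma,\operatorname{Diff}_\Gamma D)$ is globally $F$-regular.
2. $-(K_U+\Gamma+D)$ is nef over $T$, and $\Gamma$ is not contracted.

Then $(U,D')$ is globally $F$-regular over that neighbourhood whenever $0\le D'\le\Gamma+D$ and $\lfloor D'\rfloor=0$.

**(F5)** [Kee99, Theorem 0.2, Lemma 1.4; relative form in CT20] Let $Y\to Z$ be projective, $L$ a nef $\mathbb Q$-divisor, and $D$ a prime divisor with $L-\epsilon D$ ample for some $\epsilon>0$, all over $Z$. If $D^\nu\to D$ is a universal homeomorphism and $L|_{D^\nu}$ is semiample over $Z$, then $L$ is semiample over $Z$.

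**(F6)** [Kol13, §§3.3, 4.1] Let $(Y,D)$ be plt at a codimension one point $x$ of $D$. Then $D$ is regular at $x$, and there is an integer $m_x\ge1$ such that $m_xG$ is Cartier at $x$ for every Weil divisor $G$. Moreover,
$$\operatorname{coeff}_x\operatorname{Diff}_D\Big(\sum b_jB_j\Big)=1-\frac1{m_x}+\frac{\sum k_jb_j}{m_x},$$
where the $k_j\ge0$ are integers and $k_j>0$ exactly when $x\in B_j$.

**(F7)** [Ale94, §6; AM04] Fix $\epsilon>0$. Let $(F,D)$ be a projective surface pair with all log discrepancies at least $\epsilon$ and with $-(K_F+D)$ nef and big. Then the minimal resolution of $F$ has bounded Picard number, and its exceptional curves have self-intersection at least $-2/\epsilon$. Hence intersection numbers of Weil divisors on $F$ have a common denominator depending only on $\epsilon$.

We also use standard surface theory [Tan18]: the cone and base point free theorems, inversion of adjunction, and the connectedness lemma. The last says that if $-(K+D)$ is nef and big over the base of a contraction, then the non-klt locus is connected near each fibre.

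Finally, we use Lipman's results [Lip69] on birational models of a rational surface singularity. Exceptional curves can be contracted, nef divisors are semiample, and nef line bundles on a resolution have vanishing $R^1$.

## 3. Invariants of a pl-flipping contraction

Fix an integer $I\ge2$ and put $Q=(2I)!$. A *germ* is a pl-flipping contraction $f\colon(X,S+B)\to Z$ with $IB$ integral, $Z$ affine, and $\operatorname{Exc}f=f^{-1}(z)$ for a point $z$. We shrink $Z$ around $z$ freely. A germ is *bad* if it has no flip. Existence of flips is local on $Z$, so we must show that there are no bad germs.

Let $S^\nu\to T$ be the Stein factorisation of $S^\nu\to Z$. By (F2), there is a single point $o\in T$ over $z$. Put
$$B_S=\operatorname{Diff}_SB,\qquad A=-(K_{S^\nu}+B_S).$$
Since $A$ is ample, $T$ is klt for some boundary and so has rational singularities.

By (F5), every $f$-numerically trivial divisor is $\mathbb Q$-linearly trivial over $Z$. So every divisor on $X$ is $\mathbb Q$-linearly equivalent over $Z$ to a multiple of $S$. Define $\lambda>0$ by
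$$K_X+S+B\sim_{\mathbb Q,Z}\lambda S.$$
A flip is thus a small projective modification of $Z$ on which $S$ is $\mathbb Q$-Cartier and ample.

By [HWb, Lemma 2.8], applied at $o$, there are:

- a curve $\Gamma$ over $o$, and a morphism $\tilde S\to S^\nu$ extracting only $\Gamma$ (the identity if $\Gamma\subset S^\nu$);
- a birational morphism $h\colon\tilde S\to W$ over $T$ that does not contract $\Gamma$.

They have the following properties. Let $\tilde B$ be the strict transform of $B_S$ with $\Gamma$ removed, let $B_W=h_*\tilde B$, and let $a=a(\Gamma;S^\nu,B_S)>0$. Then $(W,\Gamma+B_W)$ is plt, $-(K_W+\Gamma+B_W)$ is ample over $T$, and
$$P:=-h^*(K_W+\Gamma+B_W)\ \le\ -(K_{\tilde S}+\Gamma+\tilde B)=A-a\Gamma .$$
Here and below we omit obvious pullbacks. Thus $P$ is the nef part of the Zariski decomposition of $A-a\Gamma$ over $T$.

Fix such a choice for each germ. Then $\Gamma\cong\mathbb P^1$. Define
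$$\Theta=\sum\theta_xx=\operatorname{Diff}_\Gamma B_W,\qquad \chi=P\cdot\Gamma=2-\deg\Theta>0,$$
$$\Xi=A-P,\qquad V=\Xi\cdot(A+P).$$
The divisor $\Xi$ is effective, lies over $o$, and has coefficient $a$ along $\Gamma$. Since $\Xi\cdot P=a\chi$, $\Xi\cdot A\ge0$ and $\Xi^2<0$,
$$0<V\le2a\chi. \tag{1}$$

Every class in $N^1(\tilde S/T)$ has a unique representative supported over $o$. This defines an intersection form on $N^1(\tilde S/T)$, for which $V=A^2-P^2$.

**Lemma 3.1.** *For a bad germ, $\theta_x+\chi\le1$ for every $x\in\Gamma$. Equivalently, $\sum_{y\ne x}\theta_y\ge1$. The support of $\Theta$ has at least three and fewer than $2I$ points.*

*Proof.* Suppose that $\sum_{y\ne x}\theta_y<1$. Choose homogeneous coordinates $u,v$ with $x=\{v=0\}$. For any effective divisor $D$ and $q=p^n\gg0$, the binary form defining $\lfloor(q-1)\Theta\rfloor+D$ contains a monomial $u^iv^j$ with $i,j<q$. By Fedder's criterion, $(\Gamma,\Theta)$ is globally $F$-regular.

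By (F4), $(W,\Gamma+B_W)$ is purely globally $F$-regular over $T$. Pull back to $\tilde S$, decrease the boundary, and push forward, as in [HWb, proof of Proposition 2.9]. This shows that $(S^\nu,B_S)$ is globally $F$-regular over $T$. By (F3) the flip exists, a contradiction.

The last assertion follows because, by (F6), each nonzero $\theta_x$ lies in $[1/I,1)$. ∎

**Lemma 3.2.** *For a bad germ, $\lambda a\le2Q^2$. Hence $\lambda V\le4Q^2\chi$.*

*Proof.* Choose a Weil divisor $S'\sim S$ not containing $S$. Let $M$ be the strict transform of $S'|_{S^\nu}$ on $\tilde S$, with $\Gamma$ removed. Then
$$A\equiv-\lambda(M+\beta\Gamma)\quad\text{for some }\beta\in\mathbb Q.$$
For a curve $\gamma\subset S^\nu$, let $m_\gamma$ be the integer in (F6). The coefficient of $\gamma$ in $S'|_{S^\nu}$ lies in $\frac1{m_\gamma}\mathbb Z$, and its coefficient in $B_S$ is at least $1-1/m_\gamma$. Also fix a Weil divisor $\Gamma_0\sim\Gamma$ on $\tilde S$ not containing $\Gamma$.

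Let $U$ be obtained from $\tilde S$ by contracting some curves over $o$ other than $\Gamma$, and push all divisors forward to $U$. Since $P$ is nef, the negativity lemma shows that the pullback of $K_U+\Gamma+B_U$ is at most $-P$. Hence $(U,\Gamma+B_U)$ is plt, and its different $\Theta_U=\sum\theta_{U,x}x$ satisfies $\Theta_U\le\Theta$.

By (F6), at most one curve $\gamma\ne\Gamma$ with $m_\gamma>1$ passes through a given point $x\in\Gamma\subset U$. Put $q_{U,x}=m_xm_\gamma$, or $q_{U,x}=m_x$ if there is no such curve. Then
$$1-\theta_{U,x}\le1/q_{U,x}. \tag{2}$$
The vector $\phi_U=(M\cdot\Gamma,\ \Gamma_0\cdot\Gamma)$, computed on $U$, is a sum of local contributions $\phi_{U,x}\in q_{U,x}^{-1}\mathbb Z^2$.

Let $x_0$ be a point where $\theta_x$ is largest. For $x\ne x_0$, Lemma 3.1 gives $2\theta_x+1/I<2$, so $q_{U,x}<2I$ by (2). Writing $q_U=q_{U,x_0}$, we obtain
$$Q\phi_{U,x}\in\mathbb Z^2\ \ (x\ne x_0),\qquad Qq_U\phi_U\in\mathbb Z^2,\qquad \chi\le1/q_W. \tag{3}$$

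Suppose first that $\Gamma$ is the only curve of $\tilde S$ over $o$. Then $\tilde S=S^\nu=W$, $a\le1/m_\Gamma$, and $m_\Gamma\beta\in\mathbb Z$. By (3),
$$\frac{\lambda}{m_\Gamma Qq_W}\le A\cdot\Gamma\le\chi\le\frac1{q_W}.$$
So $\lambda a\le Q$.

Otherwise there are two surfaces $U_1\to U_2$ as above, one of them equal to $W$, that differ by the contraction of a single curve $C$ meeting $\Gamma$. Indeed, if $W$ has a curve over $o$ other than $\Gamma$, take $U_1=W$. If not, take $U_2=W$ and keep one more curve of $\tilde S$ on $U_1$. Since $\Gamma$ is smooth on $U_2$, the curve $C$ meets $\Gamma$ in a single point $x$.

On $U_i$ put
$$\alpha_i=A\cdot\Gamma,\qquad d_i=-\Gamma^2,\qquad \chi_i=\alpha_i+ad_i=2-\deg\Theta_{U_i}.$$
Since $A$ is nef and $A\cdot C>0$, we have $0\le\alpha_1<\alpha_2$. Also $d_1>d_2>0$. With $\delta=|\det(\phi_{U_1},\phi_{U_2})|$, this gives
$$0<\lambda a\delta=a(\alpha_2d_1-\alpha_1d_2)\le\chi_1\chi_2 .$$

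If $x=x_0$, both differents agree with $\Theta$ away from $x_0$. Then $\chi_i\le1/q_{U_i}$ by Lemma 3.1 and (2), while $\delta\ge1/(Q^2q_{U_1}q_{U_2})$. So $\lambda a\le Q^2$.

If $x\ne x_0$, then $Q(\phi_{U_1}-\phi_{U_2})\in\mathbb Z^2$, so $\delta\ge1/(Q^2q_W)$. Also $\chi_1\chi_2\le2/q_W$. So $\lambda a\le2Q^2$.

The second assertion follows from (1). ∎

Next we construct complements whose index is controlled by $\chi$. We lift sections by Frobenius traces, as in [HX15, HWb].

**Lemma 3.3.** *Consider a bad germ, and let $N$ be a multiple of $I$ with $N\chi\ge2I+2$. After shrinking $Z$, there is $H\ge0$ such that:*

1. *$(X,S+B+H)$ is lc and $N(K_X+S+B+H)\sim0$;*
2. *$(S^\nu,\operatorname{Diff}_S(B+H))$ is lc, and $\Gamma$ is its only lc place.*

*Proof.* Take a projective resolution $g\colon U\to X$ on which the strict transform $S_U$ is smooth and dominates $\tilde S$. Choose a rational 3-form $\omega$ with a simple pole along $S_U$ whose residue has a simple pole along $\Gamma$. Use $\omega$ and its residues to define all canonical divisors. Then $A_U=-g^*(K_X+S+B)$ does not contain $S_U$ and restricts to $A$. Likewise $P$ does not contain $\Gamma$ and restricts to $-(K_\Gamma+\Theta)$.

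Choose $F\ge0$ on $U$, exceptional and anti-ample over $X$. Choose $F_1\ge0$ on $S_U$, exceptional and anti-ample over $W$. Let $F'$ be $F|_{S_U}$ with $\Gamma$ removed. For rational $0<\epsilon\ll\epsilon_1\ll1$, the divisors
$$L_2=(N+1)A_U-\epsilon F,\qquad L_1=(N+1)P-\epsilon_1F_1-\epsilon F'$$
are ample on $U$ and $S_U$ respectively, and $L_2|_{S_U}\ge L_1+a\Gamma$. Moreover $L_1|_\Gamma=L_0-D$, where
$$L_0=-(N+1)(K_\Gamma+\Theta),\qquad D\ge0,\qquad\deg D<1.$$

By Lemma 3.1, $\deg\lfloor L_0\rfloor\ge2$. Choose an affine coordinate $u$ on $\Gamma$ with $0,\infty\notin\operatorname{Supp}D$. Choose a rational function $\varphi\ne0$ with $\operatorname{div}\varphi+\lfloor L_0\rfloor\ge2\cdot\infty$.

For $q=p^n\gg0$, let $w(u)$ be the polynomial with $w(0)=1$ and zero divisor $\lceil qD\rceil$. Its degree is less than $q$. The form
$$\eta_0=\varphi^q\,u^{q-1}w(u)\,du$$
satisfies $\operatorname{div}\eta_0+qL_1|_\Gamma\ge0$. If $\mathcal C$ denotes the Cartier operator, then $\mathcal C^n\eta_0=\varphi\,du$.

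By Serre vanishing, for $q\gg0$ the form $\eta_0$ is the residue of some
$$\eta_1\in H^0(K_{S_U}+\Gamma+\lceil qL_1\rceil)\subset H^0(K_{S_U}+\lceil qL_2\rceil|_{S_U}).$$
For the same reason, $\eta_1$ is the residue of some $\eta_2\in H^0(K_U+S_U+\lceil qL_2\rceil)$. Write
$$\mathcal C^n\eta_2=\sigma\omega\in H^0(K_U+S_U+\lceil L_2\rceil).$$
The Cartier operator commutes with residues, so the iterated residue of $\sigma\omega$ is $\varphi\,du$. In particular, $\sigma$ is a unit at the generic point of $S_U$, and $\sigma|_{S_U}$ is a unit at the generic point of $\Gamma$.

Put
$$H=\tfrac1N\operatorname{div}_X\sigma-(K_X+S+B).$$
Since $\lfloor(N+1)B\rfloor=NB$, this divisor is effective. It does not contain $S$.

The crepant transform of $\operatorname{Diff}_S(B+H)$ on $W$ has the form $\Gamma+D_W$, where $D_W\ge0$ does not contain $\Gamma$. Its different on $\Gamma$ is
$$\Theta^+=\tfrac1N\operatorname{div}(\sigma|_\Gamma)-K_\Gamma .$$
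From $\operatorname{div}(\varphi\,du)\ge-L_0$ we get $N\Theta^+\ge(N+1)\Theta$. So $\Theta^+-\Theta$ is effective of degree $\chi$, with at least three points in its support. By Lemma 3.1, every coefficient of $\Theta^+$ is less than one.

Thus $(W,\Gamma+D_W)$ is plt near $\Gamma$, and by connectedness it is plt over a neighbourhood of $o$. This proves assertion 2. Assertion 1 follows from (F2). ∎

## 4. From one bad germ to another

Fix a bad germ, and fix $N$ and $H$ as in Lemma 3.3. Shrink $Z$ so that every lc centre of $(X,S+B+H)$ meets $f^{-1}(z)$. Strict transforms keep their names.

The following criterion is a variant of the pencil construction in [HWb].

**Lemma 4.1.** *Let $Y\to Z$ be projective and birational, with $Y$ $\mathbb Q$-factorial. Let $E\ne S$ be a prime divisor such that no other prime divisor is exceptional over $Z$, and such that $S\cap E$ lies over $z$. Suppose that, for some rational $\tau>0$, the divisor $S-\tau E$ is semiample over $Z$ and numerically trivial on $S\cap E$. Then $f$ has a flip.*

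*Proof.* Choose $m$ with $mS$ and $m\tau E$ Cartier. Take the normalised blow-up of $\mathcal O(-mS)+\mathcal O(-m\tau E)$. Removing the common part from the pullbacks of $mS$ and $m\tau E$ gives disjoint effective Cartier divisors $D_1,D_2$. Their difference $D_1-D_2$ is the pullback of $m(S-\tau E)$. Hence $D_1$ is semiample over $Z$. Let $X^+$ be its ample model.

The divisor $D_1$ is trivial on the strict transform of $E$. So $E$ is contracted on $X^+$ if it is exceptional over $Z$. An exceptional divisor $F$ of the blow-up is projective and satisfies $D_1^2\cdot F=D_1\cdot D_2\cdot F=0$, so it is also contracted. Thus $X^+\to Z$ is small, and $S$ is ample on $X^+$. ∎

### Extracting a divisor

First, $\lfloor B+H\rfloor=0$. Otherwise let $E$ be a component. Every curve of $S\cap E$ has coefficient one in the different, so $S\cap E=\Gamma$. Since $\Gamma^2<0$ on $S^\nu$, we get $E\cdot\Gamma<0$. Then Lemma 4.1 applies with $Y=X$, a contradiction.

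Every lc place $F\ne S$ of $(X,S+B+H)$ satisfies $\operatorname{ord}_FH=a(F;X,S+B)>0$. Such places exist by (F2). Put
$$\mu=\min_F\frac{\operatorname{ord}_FS}{\operatorname{ord}_FH}\ge0 .$$
The minimum is attained on any log resolution. For small $\epsilon>0$, the pair
$$\big(X,(1-\epsilon)S+B+(1+\epsilon\mu)H\big)$$
is lc, and its lc places are exactly the minimisers.

Take a $\mathbb Q$-factorial dlt modification of this pair. By (F1), we may run on it a $(K+B+\mathrm{Exc})$-MMP over $X$. Since $(X,B)$ is klt and $\mathbb Q$-factorial, the MMP ends with $X$. Its last step
$$\pi\colon Y_0\to X$$
contracts a single minimiser $E$, and $(Y_0,E+B)$ is $\mathbb Q$-factorial and plt.

Set
$$c=\operatorname{ord}_ES\ge0,\qquad e=\operatorname{ord}_EH>0,\qquad \lambda'=\lambda c+e.$$
On $Y_0$ define
$$L=-\pi^*S=-S-cE,\qquad \kappa=-(K+S+E+B).$$
Then
$$\kappa\sim_{\mathbb Q,Z}\lambda L-eE=-\lambda S-\lambda'E. \tag{4}$$
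The pair $(Y_0,S+E+B+H)$ is lc, and $N(K+S+E+B+H)\sim0$.

The centre $\pi(E)$ meets $S$, so $S\cap E\ne\emptyset$ on $Y_0$. By adjunction and Lemma 3.3, $S\cap E=\Gamma$. So the normalisation of $S\subset Y_0$ is $\tilde S$.

A *model* is a $\mathbb Q$-factorial variety $Y$, projective over $Z$, with a birational map $Y_0\dashrightarrow Y$ over $Z$ that is an isomorphism in codimension one and at the generic point of $\Gamma$. Every divisor on a model is $\mathbb Q$-linearly equivalent over $Z$ to a combination of $S$ and $E$. These two divisors form a basis of $N^1(Y/Z)$.

**Lemma 4.2.** *The following hold on every model $Y$.*

1. *We have $S\cap E=\Gamma$. The pair $(S^\nu,\operatorname{Diff}_S(E+B+H))$ is plt with reduced part $\Gamma$, and $(Y,S+B+H)$ is plt near $S$.*
2. *We have $E|_{S^\nu}=\iota\Gamma$ for some $\iota>0$ independent of $Y$. Moreover $E\cdot\Gamma<0$, $L\cdot\Gamma\ge0$ and $\kappa\cdot\Gamma>0$.*
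3. *Suppose that $c>0$. Then $E$ lies over $z$, the pair $(Y,E+B+H)$ is plt, and $S|_{E^\nu}=\iota\Gamma$. The pair $(E^\nu,\operatorname{Diff}_E(S+B+H))$ is plt with reduced part $\Gamma$.*

*Proof.* The surface pair in assertion 1 is crepant to the one in Lemma 3.3. So assertion 1 follows from adjunction and (F2).

For assertion 2, $E\cdot\Gamma=\iota\Gamma^2<0$ on $S^\nu$. The divisor $L$ is semiample on $Y_0$, so it has an effective representative not containing $\Gamma$. This gives $L\cdot\Gamma\ge0$ on every model. Now use (4).

For assertion 3, $\pi(E)\subset S$, so $\pi(E)=\pi(\Gamma)$ lies over $z$. We claim that the only lc centres of $(Y_0,S+E+B+H)$ are $S$, $E$ and $\Gamma$.

Suppose that another lc centre meets $S$. Choose an effective Cartier divisor $G$ containing it but not containing $\Gamma$. By assertion 1 and (F2), adding a small multiple of $G$ keeps the pair lc near $S$. This is a contradiction.

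Suppose instead that an lc place $F$ has centre disjoint from $S$. Then
$$\operatorname{ord}_F\pi^*S=c\operatorname{ord}_FE,\qquad \operatorname{ord}_F\pi^*H=e\operatorname{ord}_FE+\operatorname{ord}_FH_{Y_0}.$$
The minimality of $\mu=c/e>0$ forces $\operatorname{ord}_FH_{Y_0}=0$. Then $F\ne E$ is an lc place of the plt pair $(Y_0,E+B)$, again a contradiction.

This proves the claim. It then holds on every model, since the lc places are the same. Removing $S$ from the boundary shows that $(Y,E+B+H)$ is plt. Adding a small multiple of any effective Cartier divisor not containing $\Gamma$ preserves log canonicity. By adjunction, the pair on $E^\nu$ is therefore plt with reduced part $\Gamma$. Finally, $S$ and $E$ are both regular at the generic point of $\Gamma$, and the intersection product is symmetric, so $S|_{E^\nu}=\iota\Gamma$. ∎

If $c>0$ and $S\cdot\Gamma>0$, write $\operatorname{Diff}_E(S+B+H)=\Gamma+D_E$. Then
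$$(E^\nu,D_E)\text{ is klt, and }-(K_{E^\nu}+D_E)\sim_{\mathbb Q}\Gamma\text{ is nef and big.} \tag{5}$$

**Lemma 4.3.** *Let $Y$ be a model, let $D\in\{S,E\}$, and let $R$ be an extremal ray over $Z$ with $D\cdot R<0$. If $D=E$, assume that $c>0$ and $S\cdot\Gamma>0$. Then $R$ is spanned by a curve, and its supporting divisor is semiample over $Z$.*

*The $D$-flip of $R$ exists and is a model in each of the following cases:*

1. *$D=S$ and $[\Gamma]\notin R$.*
2. *$D=E$, $S\cdot R>0$, and the contraction of $R$ is small.*

*Proof.* The cone of curves of $D^\nu$ over $Z$ is generated by finitely many curves, and nef divisors on $D^\nu$ are semiample. For $D=S$ this holds because $T$ has rational singularities. For $D=E$ it follows from (5). Being $D$-negative and extremal, $R$ lies in the image of this cone. The first assertion now follows from (F5).

In case 1 the contracted curves lie in $S$ and not in $E$, so $E\cdot R\ge0$. If $E\cdot R>0$, the contraction is pl-flipping for $(Y,S+B+H)$, since $K+S+B+H\equiv-E$. If $E\cdot R=0$, it is pl-flipping for $(Y,S+B)$, by (4).

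Apply (F4)(2) to the pair of Lemma 4.2(1) and the contraction of all curves of $S^\nu$ over $o$ other than $\Gamma$. This gives the $F$-regularity required in (F3), so the flip exists.

In case 2 the contraction is pl-flipping for $(Y,E+B+H)$. The induced morphism on $E^\nu$ is birational. It does not contract $\Gamma$, because $\Gamma^2>0$, and every contracted curve meets $\Gamma$. Again (F4)(2) and (F3) apply.

Both $D$ and the supporting divisor remain $\mathbb Q$-Cartier after the flip. So the flip is $\mathbb Q$-factorial, and it is a model. ∎

### Making $S$ nef

We run the $S$-MMP over $Z$ from $Y_0$. At each stage there will be an extremal ray $R^-$ with
$$S\cdot R^-\ge0\ge E\cdot R^-.$$
On $Y_0$ this is the ray of $\pi$. Afterwards it is the ray of the most recent flipped curves.

Suppose that $S$ is not nef on $Y_i$, and let $R$ be the other extremal ray, so $S\cdot R<0$. If $[\Gamma]\in R$, then some $S-\tau E$ with $\tau>0$ supports $R$. Lemmas 4.3 and 4.1 would then give a flip of $f$. So $[\Gamma]\notin R$ and $E\cdot R\ge0$. Lemma 4.3 gives a flip $Y_i\dashrightarrow Y_{i+1}$.

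- If $E\cdot R>0$, the flipped curves lie in $E$ and hence not in $S$. So $S_i^\nu\to S_{i+1}^\nu$ is a morphism contracting the flipping curves. This can happen only finitely often.
- If $E\cdot R=0$, then $E\cdot R^-=0$ on $Y_{i+1}$. Since $E\cdot\Gamma<0$, the other ray of $Y_{i+1}$ is $E$-negative. By the preceding paragraph it is not $S$-negative, so $S$ is nef on $Y_{i+1}$.

We obtain a finite sequence of models
$$Y_0\dashrightarrow Y_1\dashrightarrow\cdots\dashrightarrow Y_n,\qquad S\text{ nef on }Y_n.$$

**Lemma 4.4.** *We have $c>0$, and $S\cdot\Gamma>0$ on $Y_n$.*

*Proof.* Suppose that $c=0$. Then $S|_{\tilde S}\equiv-A/\lambda$. By the negativity lemma, it is $\mathbb Q$-linearly equivalent over $T$ to a divisor supported over $o$ with positive coefficient along $\Gamma$. The flips are isomorphisms away from the fibre over $z$ and at the generic point of $\Gamma$. So the same is true of $S|_{S_n^\nu}$. This contradicts nefness, again by the negativity lemma.

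Suppose that $S\cdot\Gamma=0$ on $Y_n$. On $E^\nu$ we then have $\Gamma^2=0$. Also $K_{E^\nu}\cdot\Gamma<0$, because $\kappa\cdot\Gamma>0$. By Riemann–Roch, $\Gamma$ has Iitaka dimension one, so it is semiample. Since $S-\epsilon E$ is ample, (F5) shows that $S$ is semiample over $Z$. Its ample model contracts $E$ and is a flip of $f$, a contradiction. ∎

Since $c>0$, the sequence above is the $S$-MMP with scaling of $L$. So there are numbers
$$0=s_0<s_1<\dots<s_n<s_{n+1}=\infty$$
such that $L+sS$ is nef on $Y_i$ for $s_i\le s\le s_{i+1}$. The flip $Y_{i-1}\dashrightarrow Y_i$ is $(L+s_iS)$-trivial.

**Proposition 4.5.** *The divisor $S$ on $Y_n$ defines a pl-flipping contraction*
$$f'\colon(Y_n,E+B)\to Z',\qquad K+E+B\equiv_{Z'}\lambda'E.$$
*Its exceptional locus is disjoint from $S$, and its germ at some point of $Z'$ is bad.*

*Proof.* Suppose that $S$ is not ample, and let $R$ be the $S$-trivial ray. From $(L+s_nS)\cdot R\ge0$ we get $E\cdot R\le0$. The inequality is strict, since $S$ and $E$ span $N^1$.

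Lemma 4.3 gives the contraction $f'$ of $R$. It is small because $S|_{E^\nu}$ is big. Its exceptional curves lie in $E$, differ from $\Gamma$, and have $S$-degree zero. They are therefore disjoint from $S$. Formula (4) gives the stated numerical equivalence.

It remains to exclude two possibilities: that $S$ is ample on $Y_n$, or that $f'$ has a flip. In either case there is a model on which $S\cdot\Gamma>0$ and $S+\tau E$ is ample for some $\tau>0$.

Increase $\tau$ to the boundary of the nef cone, which is reached because $E\cdot\Gamma<0$. We find a ray $R$ with $E\cdot R<0<S\cdot R$, and Lemma 4.3 contracts it. If the contraction is divisorial, its image is small over $Z$ and $S$ is ample there. This is a flip of $f$.

If the contraction is small, flip it by Lemma 4.3. The flipped curves lie in $S$ and not in $E$, so $E^\nu$ undergoes a nontrivial birational contraction. Its Picard number drops, and $\Gamma^2>0$ persists. We may therefore repeat the step with a larger $\tau$.

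After finitely many steps we obtain a flip of $f$, a contradiction. ∎

## 5. The invariant increases

Let $\Gamma',a',\Xi',V'$ be the data of Section 3 for the new bad germ. The constant $I$ is unchanged.

By (4), $\kappa$ is a positive multiple of $L+(e/\lambda')S$, and $0<e/\lambda'<1$. Choose $\ell$ with $s_\ell<e/\lambda'\le s_{\ell+1}$. Then $\kappa$ is nef on $Y_\ell$. Define
$$v=\kappa^2\cdot E\quad\text{on }Y_\ell.$$

For $1\le i\le\ell$ we have $s_i<1$, so the flipping rays leading up to $Y_\ell$ are $E$-positive. Hence there are morphisms $\tilde S\to S_i^\nu$ for $i\le\ell$.

**Lemma 5.1.** *We have $v\ge V/c$.*

*Proof.* For a class $u$ in the cone spanned by $L$ and $\kappa$, choose $i\le\ell$ such that $u$ is nef on $Y_i$. On that model define
$$v(u)=u^2\cdot E,\qquad \psi(u)=u\cdot S\cdot E=\iota\,(u\cdot\Gamma).$$
Let $P(u)$ be the pullback of $u|_{S_i^\nu}$ to $\tilde S$.

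These definitions agree on walls, where $u$ descends to the base of the flip. So they are continuous and piecewise polynomial in $u$. Since $L\cdot\Gamma\ge0$ on every model,
$$\psi(u+tL)\ge\psi(u)\qquad(t\ge0). \tag{6}$$

The morphism $\tilde S\to S_i^\nu$ successively contracts $u$-nonpositive curves. So $P(u)$ is the nef part of $u|_{\tilde S}$ over $T$.

For $0\le y\le e$, put $u_y=\lambda L-yE$. Then $P(u_0)=A$ and $P(u_e)=P$. Away from the walls, $\frac d{dy}P(u_y)^2=-2\psi(u_y)$. Hence
$$V=A^2-P^2=2\int_0^e\psi(u_y)\,dy.$$

Now put
$$w_y=\kappa-\frac{e-y}{c}S=u_y+\frac{e-y}{c}L.$$
Then $w_e=\kappa$, $v(w_0)\ge0$, and $\frac d{dy}v(w_y)=\frac2c\psi(w_y)$ away from the walls. By (6),
$$v\ge\frac2c\int_0^e\psi(w_y)\,dy\ge\frac2c\int_0^e\psi(u_y)\,dy=\frac Vc. \qquad∎$$

Let $F_i$ be the normalisation of $E\subset Y_i$. Write
$$\operatorname{Diff}_E(S+B)=\Gamma+B_i,\qquad \kappa_i=\kappa|_{F_i}=-(K_{F_i}+\Gamma+B_i).$$
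No flipping curve of the sequence $Y_0\dashrightarrow Y_n$ lies in $E$. So there are birational morphisms $F_{i+1}\to F_i$, which contract only flipped curves and push $B_{i+1}$ forward to $B_i$. In particular, $\Gamma^2>0$ on every $F_i$.

For $i\ge\ell$, the flipped curves on $Y_{i+1}$ are $\kappa$-nonpositive. By the negativity lemma, $\kappa_n$ is at least the pullback of $\kappa_\ell$. Hence
$$\operatorname{vol}(\kappa_n)\ge v. \tag{7}$$

**Lemma 5.2.** *We have $v\le V'$.*

*Proof.* *Step 1: the different of $(F_\ell,\Gamma+B_\ell)$ on $\Gamma$ is $\Theta$.*

The pullback of $\kappa|_{S_\ell^\nu}$ to $\tilde S$ is $P$, by uniqueness of the Zariski decomposition. So the different on $\Gamma$ computed through $S_\ell^\nu$ is $\Theta$.

Let $x\in\Gamma$, and choose an effective Cartier divisor $G$ on $Y_\ell$ through its image, not containing $\Gamma$. By (F2) and inversion of adjunction on surfaces, the lc threshold of $G$ at that point for $(Y_\ell,S+E+B)$ is
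$$\frac{1-\theta}{\operatorname{ord}_x(G|_\Gamma)}.$$
Here $\theta$ is the coefficient of $x$ in the different, computed through either $S$ or $E$. So the two differents agree.

*Step 2: if $0\le G\sim_{\mathbb Q}\kappa_\ell$ does not contain $\Gamma$, then $(F_\ell,\Gamma+B_\ell+G)$ is lc.*

We have $\deg G|_\Gamma=\chi$. By Lemma 3.1 and inversion of adjunction, the pair $(F_\ell,\Gamma+B_\ell+(1-\epsilon)G)$ is plt near $\Gamma$. Its anti-log canonical class $\epsilon\kappa_\ell$ is nef, and it is big by Lemma 5.1. By connectedness, the pair is plt everywhere. Now let $\epsilon\to0$.

*Step 3: counting sections.*

The new germ has surface an open subset of $F_n\setminus\Gamma$. There its divisor $A'$ equals $\kappa_n$. Take a resolution of $F_n$ dominating the extraction of $\Gamma'$, and pull back $\kappa_n$ and $\Xi'$.

The divisor $A'$ is nef over a rational singularity. By Lipman's vanishing, $H^1(\mathcal O_{m\Xi'}(m\kappa_n))=0$ for divisible $m$. Riemann–Roch gives
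$$h^0(\mathcal O_{m\Xi'}(m\kappa_n))=\frac{m^2}2\,\Xi'\cdot(2A'-\Xi')+O(m)=\frac{m^2}2V'+O(m).$$
With (7), this yields $\operatorname{vol}(\kappa_n-\Xi')\ge v-V'$.

Suppose that $v>V'$. Then $\kappa_n-\Xi'$ is big. So there is $0\le G\sim_{\mathbb Q}\kappa_n$ on $F_n$ with
$$\operatorname{ord}_{\Gamma'}G>a'=a(\Gamma';F_n,\Gamma+B_n).$$
By (5), $\Gamma$ is semiample on $F_n$, and it misses the centre of $\Gamma'$. So we may move the $\Gamma$-component of $G$ and assume that $G$ does not contain $\Gamma$.

The pair $(F_n,\Gamma+B_n+G)$ is not lc, and its log canonical divisor is $\mathbb Q$-linearly trivial. Its pushforward to $F_\ell$ is crepant, and so is not lc. This contradicts Step 2. ∎

Since $\lambda'=\lambda c+e>\lambda c$, Lemmas 5.1 and 5.2 give the key inequality
$$\lambda V<\lambda'v\le\lambda'V'. \tag{8}$$

**Lemma 5.3.** *The number $\lambda'v$ lies in a set that depends only on $I$ and $N$ and satisfies the ascending chain condition.*

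*Proof.* On each $F_i$, the pair $(F_i,\Gamma+D_E)$ is plt and $N(K+\Gamma+D_E)\sim0$. So all log discrepancies of $(F_i,D_E)$ are at least $1/N$. By (5) and (F7), intersection numbers of Weil divisors on $F_i$ have a common denominator depending only on $N$.

For a curve $\gamma\ne\Gamma$ on $F_i$, (F6) gives $1-1/m_\gamma\le1-1/N$, so $m_\gamma\le N$. Thus the coefficients of $B_i$ have bounded denominators. Away from $\Gamma$, the same holds for the restriction to $F_i$ of any Weil divisor on $Y_i$.

Let $C\subset F_n$ be a curve contracted by $f'$. It is disjoint from $\Gamma$. So there is an integer $M=M(I,N)$ such that
$$v,\quad(\Gamma^2)_{F_\ell},\quad\kappa\cdot C,\quad-E\cdot C\quad\text{all lie in }\tfrac1M\mathbb Z_{>0}.$$
By the Hodge index theorem, $v\le\chi^2/(\Gamma^2)_{F_\ell}\le4M$. Since $C^2<0$, adjunction gives $\kappa\cdot C\le-(K_{F_n}+C)\cdot C\le2$. Finally, by (4),
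$$\lambda'v=\frac{v\,(\kappa\cdot C)}{-E\cdot C}.$$
The numerator lies in a finite set, and the denominator lies in $\frac1M\mathbb Z_{>0}$. ∎

**Proof of Theorem 1.** Suppose that a bad germ exists for some $I$, with invariants $\lambda_0,V_0$. Choose a multiple $N$ of $I$ with
$$N\lambda_0V_0\ge4Q^2(2I+2).$$
By Lemma 3.2, every bad germ with $\lambda V\ge\lambda_0V_0$ satisfies $N\chi\ge2I+2$. So Lemma 3.3 applies to it with this $N$. Proposition 4.5 and (8) then produce another bad germ with larger $\lambda V$.

We can therefore iterate indefinitely with the same $I$ and $N$. This gives
$$\lambda_0V_0<\lambda_1v_0\le\lambda_1V_1<\lambda_2v_1\le\lambda_2V_2<\cdots.$$
The sequence $\lambda_{j+1}v_j$ is strictly increasing, contradicting Lemma 5.3. ∎

## 6. Deduction of Theorem 2

The papers [Bir16, BW17, GNT19, Wal18, HNT20] inherit the hypothesis $p>5$ from two results of [HX15]: the existence of pl-flips and the normality of plt centres. That their dlt results are proved contingent on the existence of flips is recorded and used in [HWb, §1].

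Theorem 1 supplies the first result. The second is false for $p=2$ [CT19]. Following [GNT19, HWa], we replace it by (F2).

For arguments on a single component $D$ of a reduced dlt boundary, one works on $D^\nu$. The map $D^\nu\to D$ is an isomorphism in codimension one and a universal homeomorphism. So it preserves connectedness, birational lifting of curves, and semiampleness. Adjunction and special termination are carried out on $D^\nu$.

The argument that glues several components is semiampleness on the whole reduced boundary, [Bir16, Theorem 1.9] and [Wal18, Theorem 1.3]. Waldron's proof adapts as follows.

**Lemma 6.1.** *Let $(Y,\Delta)$ be a projective $\mathbb Q$-factorial dlt threefold pair with rational boundary, over an algebraically closed field of characteristic $p>0$. If $(K_Y+\Delta)|_{\lfloor\Delta\rfloor}$ is nef, then it is semiample.*

*Proof.* Let $\Sigma\to\lfloor\Delta\rfloor$ be the $S_2$-fication. It is finite, surjective, and an isomorphism in codimension one. We show that it is injective.

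Every point of $\Sigma$ over a closed point $y$ comes from $D^\nu$ for some component $D$ through $y$. By (F2), each such $D^\nu$ has exactly one point over $y$.

Suppose that distinct components $D_1,D_2$ pass through $y$. By $\mathbb Q$-factoriality, $D_1\cap D_2$ contains a curve $C$ through $y$. The map $C^\nu\to\lfloor\Delta\rfloor$ has a unique lift to $\Sigma$, and this lift factors through both $D_1^\nu$ and $D_2^\nu$. So the two components give the same point of $\Sigma$ over $y$.

Thus $\Sigma\to\lfloor\Delta\rfloor$ is a universal homeomorphism. The surface $\Sigma$ is nodal in codimension one, and by adjunction it is semi log canonical with its different. The pullback of $K_Y+\Delta$ is semiample by abundance for semi log canonical surfaces [Tan16]. Semiampleness descends by [Kee99, Lemma 1.4]. ∎

With these substitutions, the published proofs apply in the following order.

1. The effective cone theorem and the contraction of pl-rays hold for every $p$ [HWa, Theorem 2.4, Proposition 2.6]. Theorem 1, special termination and Shokurov's reduction [Fuj07, Theorem 4.3.7] give flips for $\mathbb Q$-factorial dlt pairs.
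2. The proofs in [Bir16] then give log minimal models, birational contractions, dlt modifications and the ACC for lc thresholds. Those in [BW17] give the cone theorem, the base point free theorem, termination with scaling and Mori fibre spaces.
3. The proof of [GNT19, Theorem 2.13] extends the klt MMP to perfect fields and quasi-projective bases.
4. With Lemma 6.1, the proofs in [Wal18] give its Theorems 1.1, 1.2 and 1.7, Corollary 1.8 and Proposition 4.2 for lc pairs.
5. The proof of [HNT20, Theorem 1.1] uses $p>5$ only through the results of the papers in items 2–4. Its other inputs, including resolution of threefolds, Bertini-type perturbations and surface theory, hold in every characteristic.

This gives Theorem 2. ∎
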